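\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\GEN}[1]{\left\langle #1\right\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cA}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fF}{\mathfrak F}

\title{Where the Modular Isomorphism Problem can fail for $p\ge 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $p\ge5$ we prove that a finite $p$-group is determined by its group algebra over $\F$, unless it has a normal subgroup $N$ whose derived subgroup contains a cyclic subgroup that is normal but not central in $N$.
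\end{abstract}

\section{Introduction}

Among the questions on group algebras collected by Brauer \cite{Bra63} is the following, which we state over the prime field.

\begin{quote}
{\bf The Modular Isomorphism Problem}: If two finite $p$-groups $G$ and $H$ satisfy $\F G\cong\F H$, must they be isomorphic?
\end{quote}

Garc\'ia-Lucas, Margolis and del R\'io \cite{GLMdR22} showed that the answer is no for $p=2$, and pointed to the groups of odd order as an open case. In their examples the derived subgroup is cyclic and not central. We prove that for $p\ge5$ no counterexample can avoid a configuration of this kind. A $p$-group is called \emph{$p$-central} if its elements of order $p$ are central.

\begin{theorem*}
Let $p\ge5$ and let $G$ and $H$ be non-isomorphic finite $p$-groups with $\F G\cong\F H$. Then each of them has a $p$-central normal subgroup $N$ such that $N'$ contains a cyclic subgroup which is normal but not central in $N$.
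\end{theorem*}

This gives positive answers with no bound on the order, exponent, nilpotency class or derived length.

\begin{corollary*}
Let $p\ge5$. A finite $p$-group $G$ is determined by $\F G$ in each of the following cases.
\begin{enumerate}
\item No element of $G'$ is conjugate to a power of itself other than itself. This holds in particular if $\gamma_3(G)\cap(G')^p=1$.
\item Every $p$-central normal subgroup of $G$ has class at most $2$.
\item $G$ has a normal subgroup $A$ of class at most $2$ such that $[\Omega_1(Z(A)),g,g]\ne1$ for all $g\in G\setminus A$. An example is $X\wr P$, where $X\neq1$ has class at most $2$ and $P$ is any finite $p$-group.
\end{enumerate}
\end{corollary*}

Over the $p$-adic integers the analogous problem was solved affirmatively by Roggenkamp and Scott \cite{RS87} and by Weiss \cite{Wei88}. Over $\F$ the positive results concern much narrower classes. They include abelian groups \cite{Des56}, metacyclic groups \cite{San96}, and groups of class $2$ which have an elementary abelian derived subgroup \cite{San89}, two generators \cite{BdR21} or a cyclic center \cite{GLM24}. The survey \cite{Mar22} has a longer list. The closest earlier work bounds the length of the Jennings series: by $2$ in \cite{PS72}, by $3$ for odd $p$ in \cite{Her07}, and by $p$, with a proviso in the extreme case, in recent work of Tuzzolo \cite{Tuz26}. Tuzzolo deduces that a counterexample of odd order has class at least $p-1$, or a derived subgroup of exponent at least $p^2$, or an element of order $p^3$. For $p\ge5$ our theorem implies that the last two conditions both hold.

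The proof has two halves. In the first we use derivations to adjust an isomorphism of algebras until it is graded by a large common quotient $G/N=H/M$. The link between gradings and tori in Hochschild cohomology is well known, see \cite{BRyD}, and moving a torus by exponentials of root vectors goes back to Winter \cite{Win69}. In the second half $N$ and $M$ have class $2$, and we turn the algebra isomorphism into a group isomorphism. We view it as a bimodule which is cyclic over an abelian normal subgroup, imitating the generating functions of symplectic geometry. We then linearize it by a residue related to the logarithms of Dwork and Oliver \cite{Oli88}, and finish with the Krull--Schmidt theory of hermitian forms \cite{QSS79}.

We fall short of a complete solution for odd primes. The second half needs class $2$, and so groups having a subgroup $N$ as in the theorem remain open. The same is true for $p=3$ and for fields larger than $\F$.

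\section{The matchings}

Throughout, $p\ge5$, $k$ is an algebraic closure of $\F$, $W$ is its ring of Witt vectors, and $\sigma$ is the Frobenius automorphism of both. We write $[g,h]=ghg^{-1}h^{-1}$. For a $p$-group $X$, its Frattini subgroup is $\Phi(X)$, and $\Omega_i(X)$ is generated by the elements of order dividing $p^i$. We denote by $I(X)$ the augmentation ideal of $X$, and also the ideal it generates in the group ring of a group in which $X$ is normal. Put
$$\Omega_X=\Omega_1(Z(X)),\qquad K_X=I(\Omega_X)^2 .$$

Fix an isomorphism $\varphi_0\colon kG\to kH$ defined over $\F$. A \emph{matching} consists of normal subgroups $N$ of $G$ and $M$ of $H$, an identification $G/N=H/M=Q$, a $k$-algebra isomorphism $\varphi\colon kN\to kM$ and a group homomorphism $\Theta\colon G\to(kH/K_M)^\times$, such that:
\begin{itemize}
\item $\Theta(g)$ is homogeneous of degree $gN$ for the $Q$-grading of $kH/K_M$;
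\item for some unit $w$ of $kH$ we have $\Theta(n)\equiv\varphi(n)\equiv w\varphi_0(n)w^{-1}\bmod K_M$ for all $n\in N$.
\end{itemize}
The isomorphism $\varphi_0$ gives a matching with $M=H$. Identifying $I(X)/I(X)^2$ with $k\otimes X/\Phi(X)$, we obtain from $\varphi$ an isomorphism $\bar\varphi\colon k\otimes N/\Phi(N)\to k\otimes M/\Phi(M)$.

\begin{lemma}\label{tangent}
The map $\bar\varphi$ is $Q$-equivariant, and $\sigma(\bar\varphi)=v\bar\varphi$ for some $v\in1+I(Q)$.
\end{lemma}

\begin{proof}
Write $\Theta(g)=uh$ with $u\in(kM/K_M)^\times$ and $h\in H$. Conjugation by $u$ is trivial on $I(M)/I(M)^2$, which gives the first claim. We may assume that $w$ has augmentation $1$. With $v=\sigma(w)w^{-1}$ we have $\sigma(\varphi(n))\equiv v\varphi(n)v^{-1}\bmod K_M$. Now apply the map $I(M)kH\to k\otimes M/\Phi(M)$, $(m-1)h\mapsto m$. It is left $kH$-linear and kills $I(M)I(H)$.
\end{proof}

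For a $p$-group $M$ let $T=\{y\in M:[M',y]\le\Omega_M\}$. This is a subgroup of class at most $3$. Call $x\in M$ \emph{tame} if for every $\chi\in\Hom(C_M(x),\F)$ there is $y\in T$ with
$$1\ne[x,y]\in\Omega_M\quad\text{and}\quad\chi(y^p)=0 .$$
Otherwise call $x$ \emph{wild}. Central elements are wild. The theorem rests on three propositions.

\begin{proposition}\label{descent}
If in a matching $M$ is not generated by its wild elements, then there is a matching with a smaller $M$.
\end{proposition}

\begin{proposition}\label{wild}
A finite $p$-group $M$ generated by its wild elements is $p$-central. If its class is larger than $2$, then $M'$ contains a cyclic subgroup which is normal but not central in $M$.
\end{proposition}

\begin{proposition}\label{classtwo}
If there is a matching in which $M$ has class at most $2$, then $G\cong H$.
\end{proposition}

Applied to a matching with $|M|$ minimal, they prove the theorem for $H$, and by symmetry for $G$. Parts (1) and (2) of the corollary follow at once. In (3), let $N$ be a $p$-central normal subgroup and $g\in N$. Then $[\Omega_1(Z(A)),g]$ is an elementary abelian subgroup of $N$, so $g$ centralizes it. Hence $N\le A$, and (2) applies.

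\section{The descent}

\begin{proof}[Proof of Proposition~\ref{descent}]
The wild elements generate a proper characteristic subgroup of $M$. So they lie in a subgroup $M_1$ of index $p$ in $M$ which is normal in $H$. Let $\chi_0\colon M\to\F$ have kernel $M_1$; it is $H$-invariant. Put $B=kM$, $\Omega=\Omega_M$ and $K=K_M$. Let $J$ be the radical and $\varepsilon$ the augmentation of $B$. A homomorphism $\chi\colon M\to k$ defines a derivation $D_\chi\colon m\mapsto\chi(m)m$. We put $D=D_{\chi_0}$, and call the eigenvalues of $D$ and of $\ad D$ \emph{weights}.

\emph{Step 1: derivations of non-zero weight.} A derivation $X$ of $B$ corresponds to the cocycle $m\mapsto X(m)m^{-1}$ for the conjugation action. So the restricted Lie algebra of derivations modulo inner derivations is
$$\fh=\bigoplus_x H^1(M,k[x^M])\cong\bigoplus_x\Hom(C_M(x),k),$$
where $x$ runs over representatives of the conjugacy classes. The summand of $x$ has weight $\chi_0(x)$. Call a derivation $X$ \emph{small} if it has a non-zero weight and $X(B)\subseteq(z-1)^2B$ for some $z\in\Omega$. We claim that small derivations span the sum $\fh_{\ne0}$ of the non-zero weight spaces.

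Let $x\notin M_1$, $C=C_M(x)$ and $\chi\in\Hom(C,\F)$. As $x$ is tame, there is $y\in T$ with $1\ne z=[y,x]\in\Omega$ and $\chi(y^p)=0$. The group $C$ is normal of index $p$ in $C\GEN y$. By Shapiro's lemma $\chi$ corresponds to the cocycle $f\colon C\GEN y\to k[x\GEN z]$ with
$$f(y)=0,\qquad f(c)=\sum_{i=0}^{p-1}\chi(y^{-i}cy^i)\,xz^i\quad(c\in C).$$
Since $y\in T$, we have $[[[c,y],y],y]=1$. So the coefficient of $xz^i$ is a polynomial in $i$ of degree at most $2$, and $f$ takes values in $(z-1)^{p-3}k[x\GEN z]$. Induce to $M$. As $z$ is central and $p-3\ge2$, the claim follows.

Let $X$ be small and $Y$ any derivation. Then $X(B)\subseteq(z-1)^2B$, and $X$ raises the $(z-1)$-adic order, while $Y$ lowers it by at most one. Hence $X^i(a)X^l(b)=0$ and $X^iYX^l=0$ for $i+l\ge p$. Therefore $\exp X=\sum_{i<p}X^i/i!$ is an automorphism of $B$. It is trivial modulo $K$ and acts on derivations as $\sum_{i<p}(\ad X)^i/i!$.

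\emph{Step 2: moving the torus.} Let $S$ be the space of the derivations $D_\psi$ of $kN$, for $\psi\in\Hom(N,k)$, transported to $B$ by $\varphi$. Its elements are semisimple and commute, and $Y\mapsto\varepsilon Y$ is a bijection $S\to(J/J^2)^*$. Choose $\tilde D\in S$ with $\varepsilon\tilde D=\varepsilon D$, and put $E=\tilde D-D$.

For $Y\in S$ the class of $[E,Y]=-[D,Y]$ lies in $\fh_{\ne0}$. So $\varepsilon[E,Y]=0$, whence $\varepsilon YE=0$. Thus $E(B)\subseteq J^2$, and $E$ is nilpotent.

Let $\fn$ be the Lie subalgebra generated by $\fh_{\ne0}$, with lower central series $\fn^j$, and let $\fn_p$ be its $p$-envelope in $\fh$. Both are ideals of $\fh$. The derivations with values in $K$ form a restricted subalgebra which raises the $I(\Omega)$-adic filtration. So by Step 1, $\fn$ is nilpotent and the elements of $\fn_p$ are $p$-nilpotent. In $\fh/\fn_p$ the element $D$ is central, so $E$ is both semisimple and $p$-nilpotent there. Hence $E\in\fn_p$.

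Suppose that the part of $E$ of non-zero weight lies in $\fn^j$; this is true for $j=1$. The space $\fn^j/\fn^{j+1}$ is spanned by the brackets $Y$ of $j$ small derivations. The corresponding group commutator of exponentials acts as $1+\ad Y$, plus terms which are products of more than $j$ operators $\ad X$ with $X$ small. As $[\fn_p,\fn^j]\subseteq\fn^{j+1}$, it maps $D+E$ to $D+E+[Y,D]$ modulo $\fn^{j+1}$. So a product of such automorphisms moves the part of $E$ of non-zero weight into $\fn^{j+1}$.

After composing $\varphi$ with finitely many of these automorphisms, $E$ has weight zero in $\fh$. Then $E$ is semisimple and $p$-nilpotent in $\fh$, so $\tilde D=D+\ad b$ for some $b\in B$. The operator $\nabla(a)=D(a)+ba$ satisfies
$$\nabla(aa')=\nabla(a)a'+aD(a')=\tilde D(a)a'+a\nabla(a').$$
A suitable power $\nabla^{p^e}$ is semisimple and satisfies the same identities. As $B$ is local, it has an eigenvector $u$ which is a unit. Evaluating it on $ua=(uau^{-1})u$ in two ways gives $\tilde D(uau^{-1})=uD(a)u^{-1}$.

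Conjugating $\varphi$ and $\Theta$ by $u^{-1}$, we obtain a matching with $D\in S$. So there is $\psi\in\Hom(N,\F)$ such that $\varphi(n)$ has weight $\psi(n)$ for all $n\in N$. The kernel $N_1$ of $\psi$ satisfies $\varphi(kN_1)=kM_1$. Moreover $\psi=\chi_0\bar\varphi$ is $G$-invariant by Lemma~\ref{tangent}.

\emph{Step 3: refining the grading.} Write $\Theta(g)=uh$ as before. Conjugation by $\Theta(g)$ and by $h$ preserve the weights in $B/K$, so conjugation by $u$ does too. It follows that each weight component $u_i$ of $u$ satisfies $u_ia=(uau^{-1})u_i$ for all $a\in B/K$. One component $u_i$ is a unit, and for $l\ne i$ the element $u_i^{-1}u_l$ is central of non-zero weight.

Every central element of $B/K$ of non-zero weight lies in $I(\Omega)B/K$. Indeed, let $x\xi$ with $\xi\in k\Omega$ be its part in a coset $x\Omega$, where $x\notin M_1$. There is $y$ with $1\ne[y,x]\in\Omega$. Conjugation by $y$ gives $([y,x]-1)\xi\in I(\Omega)^2$, so $\xi\in I(\Omega)$.

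Thus, for the grading by $H/M_1$, the element $\Theta(g)$ has one invertible component $\Theta_1(g)$, and its other components lie in $I(\Omega)$. As $I(\Omega)^2=K$, the map $\Theta_1$ is a homomorphism. It agrees with $\Theta$ on $N$. Its degree is a surjection $G\to H/M_1$ with kernel $N_1$. Finally $Z(M)\le M_1$, so $K\subseteq K_{M_1}$, and we have a matching of $N_1$ with $M_1$.
\end{proof}

\section{The wild elements}

\begin{proof}[Proof of Proposition~\ref{wild}]
An element $y\in Z_2(M)$ of order $p$ lies in $T$ and satisfies $[M,y]\le\Omega_M$. So it commutes with every wild element, and is central. It follows that every elementary abelian normal subgroup is central. By Alperin's theorem \cite[III.12.1]{Hup67}, a maximal elementary abelian normal subgroup contains all elements of order $p$ of its centralizer. Hence $M$ is $p$-central.

Write $\Omega_i=\Omega_i(M)$. By \cite{Buc70}, all the groups $M/\Omega_i$ are $p$-central, $\Omega_i$ has exponent dividing $p^i$, and $[\Omega_i,M]\le\Omega_{i-1}$. Let $i\geq1$ and $q=p^{i-1}$. For $w\in\Omega_i$ and $g\in M$ we have $\gamma_r(\GEN{w,g})\le\Omega_{i-r+1}$ for $r\geq2$, where $\Omega_l=1$ for $l\le0$. This group has exponent dividing $\binom qr$. So the Hall--Petrescu formula gives
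\begin{equation}\label{power}
(wg)^q=w^qg^q\qquad(w\in\Omega_i,\ g\in M).
\end{equation}
In particular $w\mapsto w^q$ embeds $\Omega_i/\Omega_{i-1}$ in $\Omega_1$, and $[x,g^q]=[x,g]^q$ whenever $[x,g]\in\Omega_i$.

If $x$ is wild, then the group $\{[x,y]:y\in T\}\cap\Omega_1$ has order at most $p$. Indeed, suppose that $y_1,y_2\in T$ have independent commutators with $x$ in $\Omega_1$. The group $\GEN{y_1,y_2}$ has class less than $p$, and its derived subgroup centralizes $x$. So for $\chi\in\Hom(C_M(x),\F)$ the function $(a,b)\mapsto\chi((y_1^ay_2^b)^p)$ is linear on $\F^2$. It has a non-trivial zero, and thus $x$ is tame.

Assume that $M$ has class larger than $2$, and choose $i$ minimal with $\gamma_3(M)\le\Omega_i$. Then $g^q\in T$ for all $g\in M$. The group $\bar M=M/\Omega_{i-1}$ is $p$-central of class $3$, and $\gamma_3(\bar M)$ has exponent $p$. By the previous two paragraphs, for wild $x$ at most $p$ elements of $\Omega_1(\bar M)$ are of the form $[x,g]$.

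Let $L$ be the Lie ring of $\bar M$ under the Lazard correspondence \cite[Chapter 10]{Khu98}. A central bracket equals the corresponding commutator, so $[x,L]$ is cyclic for every wild $x$. There are wild elements $x$ and $g$ such that $c=[x,g]\in L$ is not central. For $h\in L$,
$$[c,h]=[[x,h],g]+[x,[g,h]].$$
The two summands are killed by $p$ and lie in the cyclic groups $[g,L]$ and $[x,L]$, both of which contain $c\ne0$. So they lie in $\GEN c$. Thus $\GEN c\le\bar M'$ is normal and not central in $\bar M$. If $\tilde c\in M'$ lifts $c$, then \eqref{power} shows that $\GEN{\tilde c^{\,q}}$ is normal and not central in $M$.
\end{proof}

\section{The residue}

Let $A$ be a finite abelian $p$-group. Let $\partial\colon WA\to WA\otimes A$ be the $W$-linear derivation $a\mapsto a\otimes a$, and let $\tau$ denote the coefficient of the identity, so that $\tau\partial=0$. For $u\in1+I(A)\subseteq kA$ with a lift $U\in WA$ put
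$$\rho(u)=\tau(U^{-1}\partial U)\in W\otimes A .$$
We shall use that, if $a^p=1$, then $(a-1)^r\in r!\,(a-1)W\GEN a$ for all $r\geq1$. This holds because $(a-1)^p\in p(a-1)W\GEN a$ and $v_p(r!)\le(r-1)/(p-1)$.

\begin{lemma}\label{residue}
\begin{enumerate}
\item The map $\rho$ is a well defined homomorphism. It commutes with the automorphisms of $A$, and $\rho(a)=1\otimes a$ for $a\in A$.
\item It vanishes on $1+I(\Omega_1(A))^2$.
\item Suppose that $A^{p^j}=1$, and let $\bar u\in k\otimes A$ be the class of $u-1$ modulo $I(A)^2$. Then $\chi(\rho(u))\equiv\sigma^j\chi(\bar u)\bmod p$ for all $\chi\in\Hom(A,\mathbb Z/p^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $U=1+p\beta$, then $U^{-1}\partial U=\sum_r\pm(p^r/r)\partial(\beta^r)$, which is killed by $\tau$. The rest is clear.

(2) The group is generated by the elements $1+x$ with $x=\lambda b\prod_{i=1}^m(a_i-1)$, where $m\ge2$, $a_i^p=1$, $b\in A$ and $\lambda$ is a scalar. Lift $\lambda$ to $W$. It suffices to show that $\tau(x^{r-1}\partial x)=0$ for all $r\geq1$. This is clear if $p\nmid r$.

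Let $v=v_p(r)\ge1$. In $x^{r-1}\partial x$, each term with second factor $a_i$ contains $(a_l-1)^r$ for some $l\neq i$, and so vanishes. What remains is $x^r\otimes b$. If $\tau(x^r)\ne0$, then $b^{p^{v+1}}=1$. Since $p^{2v}$ divides $x^r$, we get $\tau(x^r)\otimes b=0$.

(3) Choose a surjection $\Zp^d\to A$, and lift $U$ to $\Lambda=W[[\Zp^d]]$ and $\chi$ to $\Zp^d\to\Zp$. Let $\theta$ be the derivation $a\mapsto\chi(a)a$ of $\Lambda$, and $F$ the $\sigma$-linear endomorphism $a\mapsto a^p$. Then $\theta F=pF\theta$, and $U^p/F(U)=\exp(pw)$ for some $w\in\Lambda$. So $f=\theta U/U$ satisfies $f=Ff+\theta w$, and hence
$$f=F^jf+\sum_{i<j}F^i\theta w .$$
Map this to $kA$ and apply $\tau$. The left side gives $\chi(\rho(u))$, and $F^jf$ gives $\sigma^j\chi(\bar u)$. The other terms give zero, because $p$ divides $\chi(a)$ whenever $a^{p^{j-1}}=1$.
\end{proof}

For $e$ large, fix an additive retraction $\varpi\colon W/p^e\to\mathbb Z/p^e$. It induces natural retractions $W\otimes A\to A$ for all the finite abelian groups that we consider.

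\begin{lemma}\label{split}
Let $\cA$ be an abelian normal subgroup of a finite $p$-group $\Gamma$. Suppose that some $k\Gamma$-module is isomorphic, as a $k\cA$-module, to $k\cA/I(\cA_0)^2$ with $\cA_0\le\Omega_1(\cA)$. Then there is a cocycle $c\colon\Gamma\to\cA$ which is the identity on $\cA$. Its kernel is a complement to $\cA$.
\end{lemma}

\begin{proof}
Define $u_\gamma\in k\cA/I(\cA_0)^2$ by $\gamma\cdot1=u_\gamma$. It has augmentation $1$, and $u_{\gamma\gamma'}=u_\gamma\,\gamma(u_{\gamma'})$. Take $c(\gamma)=\varpi\rho(u_\gamma)$.
\end{proof}

\section{The case of class two}

In this section we prove Proposition~\ref{classtwo}. Fix a matching in which $M$ has class at most $2$.

\subsection*{The derived subgroups}
For a $p$-group $X$, the sums of the non-central classes span the ideal $\mathfrak d_X=Z(kX)\cap[kX,kX]$ of $Z(kX)$, and the quotient is $kZ(X)$. So $\varphi$ induces an isomorphism $\beta\colon kZ(N)\to kZ(M)$. The first assertion below is known over $\F$ \cite{BK07}.

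\begin{lemma}\label{derived}
The group $N$ has class at most $2$, and $\beta$ restricts to a $Q$-equivariant isomorphism $N'\to M'$. Moreover $\varphi(z)\equiv\beta(z)\bmod I(\Omega_1(M'))^2$ for $z\in Z(N)$.
\end{lemma}

\begin{proof}
The commutator ideal of $kM$ lies in the ideal generated by the radical of the center, so the same holds in $kN$. Let $x\in N$ be non-central. Modulo $I(N')I(N)+I(N)I(N')$, its class sum equals $\sum_t[t,x]\in k\otimes N'/\Phi(N')\gamma_3(N)$, where $t$ runs over $N/C_N(x)$. This sum is zero, since $t\mapsto[t,x]$ is a homomorphism and $p$ is odd. Therefore
$$I(N')\subseteq I(Z(N))+I(N')I(N)+I(N)I(N').$$
Nakayama's lemma in $k[N/Z(N)]$ now gives $N'\le Z(N)$.

For a subgroup $S$ write $\hat S$ for the sum of its elements. The class sums of $M$ are the elements $x\widehat{[x,M]}$, so $\mathfrak d_M\subseteq I(\Omega_1(M'))^2$. This proves the last assertion. Considering products of class sums, we also see that $1+\mathfrak d_M$ is generated by elements $1+\lambda y\hat S$, where $1\ne S\le M'$ and $y\hat S\in\mathfrak d_M$.

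For a unit $U$ of $WM$ congruent to $1$ modulo the radical, let $\ell(U)$ be the family of the sums of the coefficients of $\log U$ over the conjugacy classes. Taking determinants in the irreducible representations shows that $\ell$ is a homomorphism. It is divisible by $p$ on $1+pWM$. It is also divisible by $p$ on the obvious lifts of the above generators, because
$$\log(1+\lambda y\hat S)=\sum_r\pm\lambda^r|S|^{r-1}y^r\hat S/r$$
and $yS$ is a union of non-central classes.

Let $z\in N'$, and lift $\beta(z)$ to $U\in WZ(M)$. As $\varphi(z)$ is a product of commutators of units and lies in $\beta(z)(1+\mathfrak d_M)$, we get $\log U\in pWZ(M)$. So we may change the lift to get $\log U=0$. Then $U$ has $p$-power order. By the Berman--Higman theorem for domains of characteristic zero in which $p$ is not invertible \cite[Chapter II]{Seh78}, $U\in Z(M)$. Projecting to $k[M/M']$ shows that $\beta(z)\in M'$.

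Since $|N'|=|M'|$, we have an isomorphism $N'\to M'$. It is equivariant because $\Theta$ is a homomorphism and distinct elements of $M$ are distinct modulo $K_M$.
\end{proof}

We identify $N'=M'=Z$ and put
$$K_0=I(\Omega_1(Z))^2,\quad V=N/Z,\quad V'=M/Z,\quad\bar G=G/Z,\quad\bar H=H/Z .$$
Commutators define $Q$-equivariant alternating forms $\omega$ on $V$ and $\omega'$ on $V'$, with values in $Z$. Following Baer, we write $N^+$ for the set $N$ with the addition $n+n'=nn'[n',n]^{1/2}$, and similarly for other groups of class at most $2$. It is a $\bar G$-module, and the group $N$ is recovered from $N^+$ and $\omega$.

\subsection*{The bimodules}
Let $s=(s_1,\dots,s_m)$ be a sequence of signs. Let $G^s$ be the $m$-fold fibre product of $G$ over $Q$, divided by $\{(z_i)\in Z^m:\prod z_i^{s_i}=1\}$. It contains a copy of $Z$. For $X\le N$ let $X^s$ be the image of $X^m$. Use the same notation for $H$. Put
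$$\Gamma=(G^s\times_QH^s)/\{(z;z):z\in Z\},$$
let $E$ be the image of $N^s\times M^s$ in $\Gamma$, and embed $Z$ in $E$ as the elements $(z;1)$.

By Lemma~\ref{derived}, the tensor powers of $\varphi$ and $\Theta$ pass to these quotients. So the formulas $(n;h)\cdot a=\varphi^{\otimes m}(n)ah^{-1}$ and $(g;h)\cdot a=\Theta^{\otimes m}(g)ah^{-1}$ make
$$P_0=kM^s/K_0\qquad\text{and}\qquad P=kM^s/I(\Omega_M^s)^2$$
an $E$-module and a $\Gamma$-module respectively, and $P$ is a quotient of $P_0$.

Suppose that $\Zp^m=L\oplus L'$, with $L$ and $L'$ totally isotropic for the form $\sum s_ix_iy_i$. Let $\cA$ be the preimage in $E$ of $(V\otimes L)\times(V'\otimes L')$. It is an abelian normal subgroup of $\Gamma$.

\begin{lemma}\label{cyclic}
As $k\cA$-modules generated by $1$, we have $P_0\cong k\cA/K_0$ and $P\cong k\cA/I(\cA_0)^2$ for some $\cA_0\le\Omega_1(\cA)$. Hence Lemma~\ref{split} applies to $\Gamma$ and $\cA$.
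\end{lemma}

\begin{proof}
The action on $P_0/I(Z)P_0=k[V'^m]$ is given by an algebra homomorphism $k[\cA/Z]\to k[V'^m]$. It is onto modulo the square of the radical, because $\bar\varphi$ is bijective and $L+L'=\Zp^m$. So $1$ generates $P_0$ over $k\cA$. The first claim follows since $|\cA|=|M^s|$.

Let $\cA_0$ be generated by $\Omega_1(Z)$ and the images of $\Omega_N\otimes L$ and $\Omega_M\otimes L'$. The isomorphism $\beta$ maps $I(\Omega_N)=\{a:a^p=0\}$ onto $I(\Omega_M)$. So it induces an isomorphism $k\otimes\Omega_N\to k\otimes\Omega_M$ between the spaces of minimal generators of these ideals. By Lemma~\ref{derived} and Nakayama's lemma in $k[Z(M)^s]$, it follows that $I(\cA_0)P_0=I(\Omega_M^s)P_0$. This gives the second claim.
\end{proof}

We make two choices.

(I) Take $s=(+,-)$, $L=\Zp(1,1)$ and $L'=\Zp(1,-1)$. Then $G^s=N^+\rtimes\bar G$, where $n\in N^+$ corresponds to $(n^{1/2},n^{-1/2})$ and $\bar G$ is the diagonal. Similarly $H^s=M^+\rtimes\bar H$. Here $\cA=V\times M^+$ with $V\le\bar G$.

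(II) Take $s=(+,+,+,+)$. Choose $a,b\in\Zp$ with $a^2+b^2=-1$. Let $L$ be spanned by $(1,0,a,b)$ and $(0,1,-b,a)$, and $L'$ by $(1,0,-a,-b)$ and $(0,1,b,-a)$.

\subsection*{The forms}
A \emph{triple} $(X,Y,b)$ consists of finite $\Zp Q$-modules $X$ and $Y$ and an equivariant bilinear map $b\colon X\times Y\to Z$. A morphism to $(X',Y',b')$ is a pair of module maps $f\colon X\to X'$ and $g\colon Y'\to Y$ with $b'(fx,y')=b(x,gy')$. Triples form a Krull--Schmidt category whose Hom groups are finite of odd order. It has a duality: the dual of $(X,Y,b)$ is $Y\times X$ with the map $(y,x)\mapsto-b(x,y)$, and $(f,g)^*=(g,f)$.

Up to isomorphism, the non-degenerate hermitian objects of this category are the triples $\mathbf V=(V,V,\omega)$, with $\omega$ an arbitrary equivariant alternating form and with hermitian form $(1,1)$. Their isometries are the equivariant isometries of $\omega$. By \cite[\S3]{QSS79}, Witt cancellation holds for them. Moreover each is an orthogonal sum of isotypic parts, one for each pair of mutually dual indecomposable triples, and these parts are unique up to isometry.

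\begin{lemma}\label{isometric}
The $Q$-modules with forms $(V,\omega)$ and $(V',\omega')$ are isometric.
\end{lemma}

\begin{proof}
For $j\ge1$ put
$$V_j=\{v\in V:p^j\omega(v,V)=0\},\qquad V^{[j]}=V_j/(V_j\cap p^jV).$$
The form descends to $V^{[j]}$. This operation respects orthogonal sums and fixes the modules killed by $p^j$. We shall construct equivariant maps $f\colon V^{[j]}\to V'^{[j]}$ and $g\colon V'^{[j]}\to V^{[j]}$ such that
\begin{equation}\label{adjoint}
\omega'(fv,v')=\omega(v,gv'),
\end{equation}
and such that $gf$ and $fg$ are unipotent on $p^{j-1}V^{[j]}$ and $p^{j-1}V'^{[j]}$ respectively.

Use choice (I). Put $Y=\cA/Z=V\times V'$, and let $X$ be the abelian subgroup $N^+\times V'$ of $E$, where $V'\le\bar H$. For $\gamma\in X$ and $y\in Y$ let $b(\gamma,y)=[\gamma,y]\in Z$. Define $u_\gamma\in k\cA/K_0$ by $\gamma\cdot1=u_\gamma$ in $P_0$. Choose a lift $U_\gamma\in W\cA$, with image $\bar U_\gamma\in WY$. Let $\tau_j$ be the sum of the coefficients of the elements of $p^jY$, and put
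$$\tilde t(\gamma)=\tau_j(\bar U_\gamma^{-1}\partial\bar U_\gamma)\in W\otimes Y .$$
Its image $t(\gamma)\in W\otimes Y/p^jY$ is the residue of the image of $u_\gamma$ in $k[Y/p^jY]$. So $t$ is a homomorphism on $X/Z$. By Lemma~\ref{residue}(2) it can be computed in $P$, and hence it is $Q$-equivariant.

For $\gamma,\gamma'\in X$ we have $u_\gamma\gamma(u_{\gamma'})=u_{\gamma'}\gamma'(u_\gamma)$. Therefore
$$R=\frac{\gamma(U_{\gamma'})}{U_{\gamma'}}\cdot\frac{U_\gamma}{\gamma'(U_\gamma)}\in1+pI(Z)+I(\Omega_1(Z))^2\subseteq W\cA .$$
The divided powers of order at least $2$ of the elements of this ideal lie in $I(Z)^2$. So $\log R\equiv R-1\bmod I(Z)^2$. Let $\mu\colon I(Z)W\cA\to WY\otimes Z$ send $(z-1)a$ to $aZ\otimes z$; it kills $I(Z)^2$. Then
\begin{equation}\label{moment}
\tau_j\mu(\log R)=\tau_j\mu(R-1)=b(\gamma,\tilde t(\gamma'))-b(\gamma',\tilde t(\gamma)).
\end{equation}
On the other hand, $\log R=(\gamma-1)\log U_{\gamma'}-(\gamma'-1)\log U_\gamma$ in $W[1/p]\cA$.

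Assume that $p^jb(\gamma,Y)=0$. Then $\gamma$ fixes pointwise every coset $y\in p^jY$ of $Z$. So the part of $\log R$ in this coset is $-(\gamma'-1)\lambda_y$, where $\lambda_y$ is the part of $\log U_\gamma$ in it. If also $p^jb(\gamma',Y)=0$, this vanishes, and \eqref{moment} gives
\begin{equation}\label{closed}
b(\gamma,t(\gamma'))=b(\gamma',t(\gamma)).
\end{equation}

For arbitrary $\gamma'\in X$, the element $(\gamma'-1)\lambda_y$ has coefficients in $W$. As $X$ permutes the coset $y$, we can write $\lambda_y$ as an $X$-invariant element plus an element with coefficients in $W$, say of augmentation $a_y$. So the left side of \eqref{moment} is $-b(\gamma',\eta)$, where $\eta=\sum_{y\in p^jY}a_y\otimes y$ does not depend on $\gamma'$. Multiplying \eqref{moment} by $p^j$ gives $p^jb(X,\tilde t(\gamma)-\eta)=0$. Thus $t(\gamma)$ lies in $W\otimes(V^{[j]}\times V'^{[j]})$.

For $v\in V_j$, viewed in $N^+/Z$, let $-fv$ be the second component of $t(v;1)$. For $v'\in V'_j$ let $-gv'$ be the first component of $t(1;v')$. These are maps with coefficients in $W$, and \eqref{closed} is \eqref{adjoint}.

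Modulo the square of the radical of $k[V'^2]$, the element $(v;1)$ acts on $1$ like $(1;-\bar\varphi v)\in k\otimes Y$, and $(1;v')$ acts like $(-\bar\varphi^{-1}v';1)$. So by Lemma~\ref{residue}(3), the maps given by $f$ and $g$ on $p^{j-1}V^{[j]}$ and $p^{j-1}V'^{[j]}$ are induced by $\sigma^j(\bar\varphi)$ and its inverse. By Lemma~\ref{tangent} they are $\sigma$-invariant on the factors of the radical series of these $Q$-modules. Composing $f$ and $g$ with $\varpi$ therefore does not change their effect on these factors, and produces the required maps.

The map $h=gf$ is self-adjoint. The Fitting decomposition for $h-1$ is an orthogonal decomposition $V^{[j]}=U\perp U_0$, with $h$ unipotent on $U$ and $p^{j-1}U_0=0$. Similarly $V'^{[j]}=U'\perp U_0'$. On $U$ the map $h^{-1/2}$ is a polynomial in $h$, and $fh^{-1/2}\colon U\to U'$ is an isometry.

Suppose now that $V\cong S\perp S_1$ and $V'\cong S\perp S_1'$, where $p^j$ kills $S_1$ and $S_1'$. For large $j$ this holds with $S=0$. By the last paragraph,
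$$S^{[j]}\perp S_1\perp U_0'\cong S^{[j]}\perp S_1'\perp U_0 .$$
Cancel $S^{[j]}$. We find that the isotypic parts of $S_1$ and $S_1'$ of exponent exactly $p^j$ are isometric. Moving them into $S$ gives the same supposition for $j-1$. For $j=0$ it is the assertion.
\end{proof}

\subsection*{The extensions}
A \emph{realization} of a triple $(X,Y,b)$ consists of a group extension $\Delta$ of $Q$ by the module $X$, and a $\Delta$-module extension $\tilde Y$ of $Y$ by $Z$ on which $x\in X$ acts by $y\mapsto y+b(x,y)$. Let $\fF(X,Y,b)$ be the set of equivalence classes of realizations.

A morphism $(f,g)$ acts on realizations by pushing $\Delta$ forward along $f$ and pulling $\tilde Y$ back along $g$. A realization of a direct sum is the same as a pair of realizations of the summands. So $\fF$ preserves finite products, and is therefore an additive functor to abelian groups. Its zero is the split realization. The pairs $(\bar G,N^+)$ and $(\bar H,M^+)$ define classes $e\in\fF(\mathbf V)$ and $e'\in\fF(\mathbf V')$.

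We need a variant of Witt's extension theorem.

\begin{lemma}\label{witt}
Let $R$ be a finite ring of odd order with an involution $*$, and $\fa$ a left ideal. Suppose that $h=1+a+a^*$ with $a\in\fa$, and that $h=w^*w$ for some unit $w$. Then $h=u^*u$ for some unit $u\in1+\fa$.
\end{lemma}

\begin{proof}
The units in $1+\fa$ form a group, and replacing $h$ by $u^*hu$ for such a unit $u$ preserves the hypotheses. Let bars denote reduction modulo the radical $\mathfrak r$. Choose an idempotent $\epsilon\in\fa$ with $\bar\fa=\bar R\bar\epsilon$.

The hermitian forms $x^*y$ and $x^*\bar hy$ on $\bar R$ are isometric, and they agree on $(1-\bar\epsilon)\bar R$. By Witt's theorem $\bar h=\bar u^*\bar u$ with $\bar u\in1+\bar R\bar\epsilon$. So we may assume that $\bar h=1$. Then $\bar a=-\bar a^*=\bar\epsilon^*\bar a\bar\epsilon$. Subtracting from $a$ the skew element $\frac12\epsilon^*(a-a^*)\epsilon\in\fa$, we may assume that $a\in\mathfrak r$.

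If $a\in\fa\cap\mathfrak r^i$, then $(1-a)^*h(1-a)=1+a_1+a_1^*$ with $a_1=\frac12a^*ha-(a+a^*)a\in\fa\cap\mathfrak r^{2i}$. Iterating, we reach $h=1$.
\end{proof}

\begin{lemma}\label{same}
There is an isometry $\mathbf V\to\mathbf V'$ which maps $e$ to $e'$.
\end{lemma}

\begin{proof}
Take choice (I) and a cocycle $c\colon\Gamma\to\cA=V\times M^+$ as in Lemma~\ref{split}. Interchanging the two factors of the fibre products gives an involution of $\Gamma$, which inverts $N^+$ and $M^+$ and fixes $\bar G\times_Q\bar H$. Averaging, we may assume that $c$ commutes with it. Then $c(N^+)\subseteq M^+$ and $c(\bar G\times_Q\bar H)\subseteq V$.

The kernel of $c$ on $\bar G\times_Q\bar H$ is the graph of a homomorphism $\gamma\colon\bar H\to\bar G$ over $Q$. Define $\tilde f\colon N^+\to M^+$ by $c(n;1)=(1;-\tilde f(n))$. It is additive and is the identity on $Z$. The cocycle identity gives $\tilde f(\gamma(h)n)=h\tilde f(n)$ for $h\in\bar H$. So $\gamma$ and $\tilde f$ induce a morphism $\mathbf V'\to\mathbf V$ which maps $e'$ to $e$. Interchanging $L$ and $L'$ gives a morphism which maps $e$ to $e'$.

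Using Lemma~\ref{isometric}, identify $\mathbf V'$ with $\mathbf V$ by an isometry. Let $R=\operatorname{End}(\mathbf V)$, with the involution of the hermitian form, and let $\fa$ be the annihilator of $e$. We have shown that $Re=Re'$. As finite rings have stable range one \cite[\S20]{Lam01}, $e'=we$ for some unit $w$ of $R$.

Now take choice (II) and a complement $C$ to $\cA$ in $\Gamma$. The commutator form on $E/Z$ gives the hermitian object $\mathbf T=\mathbf V^4\perp(-\mathbf V')^4$. Here $(V',V',-\omega')$ is identified with the triple $\mathbf V'$ through $(1,-1)$, which changes the sign of the hermitian form. The realization $(\Gamma/Z,E^+)$ has class $e_{\mathbf T}=(e,e,e,e,e',e',e',e')$.

The submodules $\Lambda=(C\cap E)Z/Z$ and $\Lambda'=\cA/Z$ are complementary and totally isotropic. So the triple $\mathbf T$ is the direct sum of triples on $(\Lambda,\Lambda')$ and on $(\Lambda',\Lambda)$. The projection $\pi$ onto the second summand satisfies $\pi+\pi^*=1$. Moreover $\pi e_{\mathbf T}=0$, because $C$ splits the extension of $Q$ by $\Lambda'$, and $C\cap E$ splits the $C$-module extension of $\Lambda$ by $Z$.

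The morphism $\delta=(1,1,1,1,w,w,w,w)\colon\mathbf V\to\mathbf T$ maps $e$ to $e_{\mathbf T}$. Taking adjoints for the hermitian forms, we get
$$4(1-w^*w)=\delta^*\delta=\delta^*\pi\delta+(\delta^*\pi\delta)^*,\qquad\delta^*\pi\delta\in\fa .$$
By Lemma~\ref{witt}, $w^*w=u^*u$ for a unit $u\in1+\fa$. Then $wu^{-1}$ is the required isometry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{classtwo}]
By Lemma~\ref{same} we may identify $\bar G=\bar H$ and $N=M$, in such a way that $G$ and $H$ act on $N$ through the same action of $\bar G$. Put
$$\Gamma_1=(G\times_QH)/\{(z;z):z\in Z\},$$
and let $\Delta$ be the image of $G\times_{\bar G}H$ in $\Gamma_1$. Then $\Delta/Z=\bar G$, and the elements $(n;n)$ form a normal subgroup of $\Delta$ which we identify with $V$.

Take choice (II) and a cocycle $c\colon\Gamma\to\cA$ as in Lemma~\ref{split}. The diagonal map is a homomorphism $\Delta\to\Gamma$, which is multiplication by $4$ on $Z$. The map $E^+\to N^+$, $(n_i;m_i)\mapsto\sum n_i-\sum m_i$, is $\Delta$-equivariant and is the identity on $Z$. Composing these with $c$ and dividing by $4$ gives a cocycle $c_1\colon\Delta\to N^+$ which is the identity on $Z$.

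Let $\bar c\colon\bar G\to V$ be the induced cocycle and $t$ its restriction to $V$. The cocycle identity gives $\omega(u,tv)=\omega(v,tu)$ for $u,v\in V$. So the Fitting decomposition $V=V_0\oplus V_1$, with $t$ nilpotent on $V_0$ and bijective on $V_1$, is orthogonal.

Suppose first that $V_1=0$. Embed $N^+$ in $\Gamma_1$ by $n\mapsto(n^{1/2};n^{-1/2})$. Then $\delta\mapsto c_1(\delta)^{-1}\delta$ is a homomorphism $\bar G\to\Gamma_1$. Its two projections to $\bar G$ induce the identity on $Q$ and $1\mp t/2$ on $V$, so they are bijective. Hence the preimage in $G\times_QH$ of its image is the graph of an isomorphism $G\to H$, which induces the identity on $Q$ and on $Z$.

In general let $\bar G_0=\bar c^{-1}(V_0)$, so that $\bar G=V_1\rtimes\bar G_0$. Let $G_0$, $H_0$ and $\Delta_0$ be the preimages of $\bar G_0$. The previous paragraph, applied to the restriction of $c_1$ to $\Delta_0$, gives an isomorphism $G_0\to H_0$ inducing the identity on $Q$ and on $Z$.

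For $u,v\in V$ and $\delta\in\Delta$ we have
$$c_1(u+v)=c_1(u)+c_1(v)+\omega(u,tv),\qquad c_1(\delta v\delta^{-1})=\delta c_1(v)-\omega(\delta v,\bar c(\delta)).$$
Hence $v\mapsto\frac12\bigl(c_1(t^{-1}v)-c_1(-t^{-1}v)\bigr)$ is an additive $\bar G_0$-equivariant section $V_1\to N^+$. So the preimage $N_1$ of $V_1$ in $N$ is normalized by $G_0$ and by $H_0$, and both act on it through the same action of $Q$. Since $G=N_1G_0$ and $H=N_1H_0$, with $N_1\cap G_0=Z=N_1\cap H_0$, the isomorphism $G_0\to H_0$ and the identity of $N_1$ combine to an isomorphism $G\to H$.
\end{proof}

\begin{thebibliography}{GLMdR22}

\bibitem[BK07]{BK07} C.~Bagi\'nski and A.~Konovalov, \emph{The modular isomorphism problem for finite $p$-groups with a cyclic subgroup of index $p^2$}, Groups St Andrews 2005, Vol.~1, Cambridge Univ. Press, 2007; arXiv:math/0607292.

\bibitem[Bra63]{Bra63} R.~Brauer, \emph{Representations of finite groups}, Lectures on Modern Mathematics, Vol.~I, Wiley, New York, 1963, 133--175.

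\bibitem[BRyD21]{BRyD} B.~Briggs and L.~Rubio y Degrassi, \emph{Maximal tori in $HH^1$ and the fundamental group}, arXiv:2109.03704.

\bibitem[BdR21]{BdR21} O.~Broche and \'A.~del R\'io, \emph{The Modular Isomorphism Problem for two generated groups of class two}, Indian J. Pure Appl. Math. (2021); arXiv:2003.13281.

\bibitem[Buc70]{Buc70} J.~Buckley, \emph{Finite groups whose minimal subgroups are normal}, Math. Z. \textbf{116} (1970), 15--17.

\bibitem[Des56]{Des56} W.~E. Deskins, \emph{Finite Abelian groups with isomorphic group algebras}, Duke Math. J. \textbf{23} (1956), 35--40.

\bibitem[GLM24]{GLM24} D.~Garc\'ia-Lucas and L.~Margolis, \emph{On the modular isomorphism problem for groups of nilpotency class 2 with cyclic center}, Forum Math. (2024), doi:10.1515/forum-2023-0237.

\bibitem[GLMdR22]{GLMdR22} D.~Garc\'ia-Lucas, L.~Margolis and \'A.~del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. \textbf{783} (2022), 269--274.

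\bibitem[Her07]{Her07} M.~Hertweck, \emph{A note on the modular group algebras of odd $p$-groups of $M$-length three}, Publ. Math. Debrecen \textbf{71} (2007), 83--93.

\bibitem[Hup67]{Hup67} B.~Huppert, \emph{Endliche Gruppen I}, Springer, Berlin, 1967.

\bibitem[Khu98]{Khu98} E.~I. Khukhro, \emph{$p$-Automorphisms of finite $p$-groups}, Cambridge Univ. Press, 1998.

\bibitem[Lam01]{Lam01} T.~Y. Lam, \emph{A first course in noncommutative rings}, 2nd ed., Springer, New York, 2001.

\bibitem[Mar22]{Mar22} L.~Margolis, \emph{The Modular Isomorphism Problem: a survey}, Jahresber. Dtsch. Math.-Ver. \textbf{124} (2022), 157--196.

\bibitem[Oli88]{Oli88} R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge Univ. Press, 1988.

\bibitem[PS72]{PS72} I.~B.~S. Passi and S.~K. Sehgal, \emph{Isomorphism of modular group algebras}, Math. Z. \textbf{129} (1972), 65--73.

\bibitem[QSS79]{QSS79} H.-G. Quebbemann, W.~Scharlau and M.~Schulte, \emph{Quadratic and Hermitian forms in additive and abelian categories}, J. Algebra \textbf{59} (1979), 264--289.

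\bibitem[RS87]{RS87} K.~W. Roggenkamp and L.~Scott, \emph{Isomorphisms of $p$-adic group rings}, Ann. of Math. (2) \textbf{126} (1987), 593--647.

\bibitem[San89]{San89} R.~Sandling, \emph{The modular group algebra of a central-elementary-by-abelian $p$-group}, Arch. Math. (Basel) \textbf{52} (1989), 22--27.

\bibitem[San96]{San96} R.~Sandling, \emph{The modular group algebra problem for metacyclic $p$-groups}, Proc. Amer. Math. Soc. \textbf{124} (1996), 1347--1350.

\bibitem[Seh78]{Seh78} S.~K. Sehgal, \emph{Topics in group rings}, Marcel Dekker, New York, 1978.

\bibitem[Tuz26]{Tuz26} D.~Tuzzolo, \emph{Short Jennings series and the modular isomorphism problem}, arXiv:2610.40868.

\bibitem[Wei88]{Wei88} A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. (2) \textbf{127} (1988), 317--332.

\bibitem[Win69]{Win69} D.~J. Winter, \emph{On the toral structure of Lie $p$-algebras}, Acta Math. \textbf{123} (1969), 69--81.

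\end{thebibliography}

\end{document}
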